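# Tight and self-testing quantum Bell inequalities for all pure entangled states, and local ones for matrix product states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abiuso, Fischer and Navascués used tight connectors to obtain quantum Bell inequalities that self-test qubit tree tensor network states of bond dimension 2. We remove the restrictions on local dimension, bond dimension and geometry. For every genuinely multipartite entangled pure state we construct a single tight quantum Bell inequality, which we call a *parent inequality*. A value within $\epsilon$ of its quantum bound certifies the state and any prescribed local projective measurements, up to local isometries and complex conjugation, with error $O(\sqrt\epsilon)$. This order is optimal. For a normal translation-invariant matrix product state of any bond dimension, the inequality can be made translation invariant, with range, number of settings and robustness constant independent of the number $N$ of parties. Its classical and quantum bounds then differ by $\Omega(N)$, and $O(N^2)$ rounds certify the state to fixed accuracy without auxiliary entanglement.

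## I. Introduction

Quantum correlations between distant laboratories exceed the classical limits found by Bell [1], but they obey limits of their own [2]. A quantum Bell inequality is a linear constraint of the second kind. Saturating one sometimes determines the state and the measurements, a phenomenon known as self-testing [3].

For many parties, such inequalities are known only for special families, such as graph states [4]. Abiuso, Fischer and Navascués [5] enlarged the list by contracting tight connectors, a refinement of the tensors of Ref. [6]. Their inequalities self-test qubit tree tensor network states of bond dimension 2 at exact saturation. They proposed *local* quantum Bell inequalities as a next step.

More is known when the whole table of probabilities is prescribed. All bipartite pure entangled states can then be self-tested [7], as can all multiqubit ones [8]. Recently Han and Bu [9] extended this to all pure entangled states, assuming that finite-dimensional devices reproduce the table exactly. Such a result does not supply an inequality, because a self-testing table need not be the unique maximizer of any linear functional [10]. Even for two parties, the inequalities proposed in Ref. [11] for general Schmidt coefficients were only conjectured there to work.

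Robust tests that scale well with $N$ exist for graph and GHZ states [4, 12], and for generic multiqubit states if extra parties and Bell pairs are supplied [13]. Few-body Bell inequalities can detect the nonlocality of ground states [14] and certify a singlet subspace [15].

In this paper we prove two results. Theorem 1 gives every genuinely multipartite entangled pure state a tight, robustly self-testing quantum Bell inequality, valid for devices of any dimension. Theorem 8 gives finite-range inequalities with size-independent constants for matrix product states (MPS). To our knowledge both are new.

The first proof compares two-party tests conditioned on the outcomes of the other parties [8, 9, 16]. Lemmas 6 and 7 are quantitative counterparts of the sign comparison and linear extension arguments of Han and Bu. The new ingredients are a two-party inequality that bounds every error quadratically, and a form of conditioning that can be undone with a bounded operator. The second proof adds a term that prevents the devices from avoiding the outcomes on which they are tested.

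After fixing notation in Sec. II, we define parent inequalities in Sec. III and construct them in Sec. IV. Sec. V treats MPS and Sec. VI gives examples. We then conclude, leaving three technical proofs to the appendices.

## II. Notation

A *realization* consists of a unit vector $\Psi\in\mathcal H_1\otimes\dots\otimes\mathcal H_N\otimes\mathcal H_{\rm env}$ and finitely many finite-outcome measurements per party. The spaces may be infinite dimensional. By Naimark's theorem we take the measurements to be projective, except where POVMs are mentioned.

A *tensor polynomial* is a polynomial with **real** coefficients in the measurement projectors. We use the same symbol for the operator it defines. A *Bell functional* is a tensor polynomial of degree at most one in each party. An operator inequality is meant to hold in every realization.

A *reference* is a fixed state $\psi\in H_1\otimes\dots\otimes H_N$, with $\dim H_k<\infty$, together with fixed measurements. We write $\bar x$ for the value of $x$ on the reference measurements, and $^*$ for complex conjugation in a fixed product basis. The state is *genuinely multipartite entangled* (GME) if it factorizes across no bipartition.

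A *frame* on $H_k$ is a finite set of orthonormal bases whose projectors span the Hermitian operators. If $\dim H_k\ge2$, every operator on $H_k$ equals $\bar x$ for some polynomial $x$ in a frame. In particular we can fix a polynomial $\mathbf j_k=-\mathbf j_k^\dagger$ with $\bar{\mathbf j}_k=i\mathbb I$.

Constants $C$ may depend on the reference and on the polynomials involved, but never on the realization. An operator is called *bounded* if its norm is at most such a constant. All tensor polynomials are bounded.

## III. Parent inequalities, robust self-tests

A *nullifier* is a tensor polynomial $x$ with $\bar x\psi=0$. A Bell functional $\mathsf B$ is *tight* if $\mathsf B\ge0$ and $\langle\psi|\bar{\mathsf B}|\psi\rangle=0$. It *controls* $x$ if
$$x^\dagger x\le C\,\mathsf B. \tag{1}$$
The controlled polynomials form a left ideal. A sum of tight functionals is tight and controls whatever its terms control.

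**Definition.** The inequality $\mathsf B\ge0$ is a *parent inequality* for $\psi$ and a set $\mathcal X$ of settings if $\mathsf B$ is tight and controls every nullifier built from the settings in $\mathcal X$.

**Theorem 1.** *Let $\psi$ be a GME state of $N\ge2$ parties, with local supports $H_k$. Let $\mathcal X$ consist of any finite set of orthonormal bases of each $H_k$. After adding finitely many projective measurements on the spaces $H_k$, there is a parent inequality for $\psi$ and $\mathcal X$.*

Degenerate projective measurements are covered by coarse-graining bases. An entangled state that is not GME is covered by adding the functionals of its GME factors.

**Corollary 2.** *Let $\mathcal X$ contain a frame for each party, and let a realization, possibly with POVMs, give $\langle\mathsf B\rangle=\epsilon$. There are a product $U$ of local isometries and vectors $\xi_\pm$, with $\|\xi_+\|^2+\|\xi_-\|^2=1$, such that for every polynomial $x$ in the settings $\mathcal X$,*
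$$\big\|Ux\Psi-\bar x\psi\otimes|+\rangle^{\otimes N}\otimes\xi_+-(\bar x\psi)^*\otimes|-\rangle^{\otimes N}\otimes\xi_-\big\|\le C_x\sqrt\epsilon. \tag{2}$$

The orthogonal flags $|\pm\rangle$ record a global complex conjugation, which no Bell experiment can detect [17]. For real $\psi$ and $\bar x$ they can be absorbed into the junk.

To prove the corollary, replace each reference projector $\bar P$ by $\bar P\otimes|+\rangle\langle+|+\bar P^*\otimes|-\rangle\langle-|$, and call $\hat x$ the resulting value of $x$.

**Lemma 3.** *There are isometries $U_k:\mathcal H_k\to H_k\otimes\mathbb C^2\otimes\mathcal H_k'$, built from the frames alone, with the following property. For every polynomial $x$ in $\mathcal X$ there are finitely many one-party polynomials $\rho_\alpha$ in $\mathcal X$, on the parties where $x$ acts, such that $\bar\rho_\alpha=0$ and*
$$\|(Ux-\hat xU)\Psi\|^2\le C\sum_\alpha\|\rho_\alpha\Psi\|^2. \tag{3}$$

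The proof is in Appendix B.

*Proof of Corollary 2.* The $\rho_\alpha$ are nullifiers, so the right side of (3) is $O(\epsilon)$. Hence $\|\hat yU\Psi\|^2=O(\epsilon)$ for every nullifier $y$. Apply this to the differences $\mathbf j_k-\mathbf j_{k+1}$ and to a polynomial $q$ with $\bar q=\mathbb I-|\psi\rangle\langle\psi|$.

The operator $\hat{\mathbf j}_k$ equals $\pm i$ according to the $k$th flag. The sum of these $\hat y^\dagger\hat y$ therefore has gap at least 1, and its kernel is spanned by $\psi\otimes|+\rangle^{\otimes N}$ and $\psi^*\otimes|-\rangle^{\otimes N}$. This gives (2) for $x=1$, and (3) gives it for general $x$. Appendix B extends the conclusion to POVMs. ∎

The exponent in (2) is optimal. Keep the reference measurements and move $\psi$ a distance $\delta$ in an orthogonal direction. Then $\epsilon=O(\delta^2)$ because $\bar{\mathsf B}\psi=0$, while some frame probability changes at order $\delta$.

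## IV. Construction of parent inequalities

### A. Two parties

**Lemma 4.** *Let $\phi\in H_A\otimes H_B$ be entangled, with local supports $Q_A,Q_B$. Give each party finitely many "external" projective measurements, which need not preserve the supports. There are finitely many further "internal" projective measurements, which do preserve them, and a tight functional $\mathsf F$, such that:*

1. *the internal polynomials of either party realize every operator on its support;*
2. *$\mathsf F$ controls every nullifier of the form $\Pi\Pi'x$, where $x$ is an internal polynomial and $\Pi,\Pi'$ are external projectors, or identities, of $A$ and $B$.*

The proof is in Appendix A.

### B. The settings and the functional

We use four kinds of external settings, all determined by $\psi$ and $\mathcal X$.

*Core bases.* Take a product basis in which all amplitudes $\psi_{\vec a}$ are nonzero. For strings $\vec a,\vec b$ differing in one place, the vectors $|\vec a\rangle/\psi_{\vec a}^*-|\vec b\rangle/\psi_{\vec b}^*$ are product vectors, and they span $\psi^\perp$. Enlarge $\mathcal X$ to contain a frame for each party and a basis through each factor of these vectors. Let $\mathsf Z$ be the sum of the corresponding products of projectors. It is tight, and $\ker\bar{\mathsf Z}=\mathbb C\psi$.

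*Grid bases.* Choose one more basis for each party. A *test* $T$ is a pair $\{k,l\}$ together with a grid vector for every other party. Contracting $\psi$ with these vectors leaves a vector $\phi_T\in H_k\otimes H_l$, with supports $Q_{T,k},Q_{T,l}$.

A *point* $w$ for party $k$ is a choice of grid vector for every party except $k$. It leaves a vector $\phi_w\in H_k$, and these vectors span $H_k$. Forgetting the vector of a *partner* $l$ gives a *test through $w$*. We require:

- (G1) every $\phi_T$ is entangled;
- (G2) $\langle v|\phi_w\rangle\ne0$ for every point $w$ for $k$ and every core basis vector $v$ of $k$.

Generic bases work, because each condition fails only on the zeros of a nonzero polynomial. For (G2) this holds since $\langle v|\psi\rangle\neq0$.

For (G1) we recall the argument of Refs. [9, 18]. It suffices that any one party of a GME state, out of three or more, can be contracted so as to leave a GME state. Suppose not. A vector space is not a finite union of proper algebraic subsets, so all the contractions have rank at most one across some fixed cut. A linear space of such matrices has a common left or right factor. The original state then factorizes, a contradiction.

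*Anchors.* Take a test $T$, one of its two parties $l$, and a grid vector $u$ of $l$. Let $\tilde u$ be the normalized projection of $u$ onto $Q_{T,l}$, which is nonzero by (G2). Put $\gamma=|\langle u|\tilde u\rangle|^2$, choose a unit vector $f\in Q_{T,l}$ orthogonal to $\tilde u$, and set
$$g_\pm=\tilde u\pm\sqrt{1-\gamma}\,f,\qquad \langle g_+|g_-\rangle=\gamma=\langle g_+|u\rangle\langle u|g_-\rangle. \tag{4}$$
The components of $g_+$ and $g_-$ in $u^\perp$ are orthogonal. Hence there is a projective measurement $\{|u\rangle\langle u|,\bar M_+,\bar M_-\}$ with $\bar M_\pm g_\pm=0$, which we call an anchor. It is the usual measurement for unambiguous discrimination of $g_\pm$, with $u$ as the inconclusive outcome.

*Sign bases.* Take a point $w$ for $k$ and two tests $T,T'$ through it. Choose unit vectors $\chi\in Q_{T,k}$ and $\chi'\in Q_{T',k}$ orthogonal to $\phi_w$. For either sign, the vectors $\phi_w$, $\chi\pm\chi'$ and $i(\chi\mp\chi')$ have a real Gram matrix, so they have real coordinates in some orthonormal basis. After a generic real rotation, every vector $v$ of that basis satisfies
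$$\langle v|\phi_w\rangle\in\mathbb R\setminus\{0\},\qquad \pm\langle v|\chi'\rangle=\langle v|\chi\rangle^*. \tag{5}$$
We add one such basis for each sign.

Now let $\mathsf F_T$ be the functional of Lemma 4 for $\phi_T$, with all the above settings as external measurements. Let $\mathbf j_{T,k}$ be an internal polynomial acting as $i$ on $Q_{T,k}$.

For a grid vector $u$, let $E_u$ be the **sum** of the projectors that represent $u$ in the grid basis and in all its anchors. Then $\bar E_u\propto|u\rangle\langle u|$ and $\sum_uE_u\ge1$. Write $E_T$ and $E_w$ for the products of the $E_u$ over the vectors defining a test or a point. We will show that
$$\mathsf B=\mathsf Z+\sum_T\mathsf F_T\,E_T \tag{6}$$
is the functional of Theorem 1. It is a tight Bell functional, since each of its terms is.

### C. Comparing tests

Fix a realization, and write $\xi\approx\xi'$ if $\|\xi-\xi'\|^2\le C\langle\Psi|\mathsf B|\Psi\rangle$. Thus $x$ is controlled exactly when $x\Psi\approx0$. Put $e_u=E_u^{1/2}$, $\Psi_T=E_T^{1/2}\Psi$ and $\Psi_w=E_w^{1/2}\Psi$. For internal $x$, Lemma 4 gives
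$$\bar\Pi\bar\Pi'\bar x\phi_T=0\quad\Longrightarrow\quad\Pi\Pi'x\Psi_T\approx0. \tag{7}$$
Summing squared norms shows that (7) also holds with $e_u$ in place of $\Pi'$.

**Lemma 5.** *Let $T$ be a test on $\{k,l\}$ and let $u,u'$ be grid vectors of $l$. Let $\tau$ be an internal polynomial of $k$ with $\bar\tau\langle u'|\phi_T\rangle\in\mathbb C\langle u|\phi_T\rangle$. Then $\tau e_{u'}\Psi_T\approx m\,e_u\Psi_T$ for a bounded operator $m$ of party $l$.*

*Proof.* Let $\{P,M_+,M_-\}$ be the anchor for $T$ and $u$. Let $p$ and $s_\pm$ be internal polynomials of $l$ acting on the support as $|\tilde u\rangle\langle\tilde u|$ and $|g_\pm\rangle\langle\tilde u|$. Define a map on $\mathcal H_l$ by
$$\Omega\zeta=\big(e_us_+\zeta,\ M_+s_+\zeta,\ M_-s_-\zeta,\ (\gamma-s_+^\dagger s_-)\zeta\big).$$
Since $P+M_++M_-=1$ and $P\le E_u$,
$$\gamma\|\zeta\|^2=\langle\zeta|(\gamma-s_+^\dagger s_-)\zeta\rangle+\langle(P+M_+)s_+\zeta|s_-\zeta\rangle+\langle s_+\zeta|M_-s_-\zeta\rangle\le C\|\zeta\|\,\|\Omega\zeta\|.$$
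So $\Omega$ has a bounded left inverse. By (4) and (7), $\Omega p\Psi_T\approx(e_u\Psi_T,0,0,0)$. Hence $p\Psi_T\approx Ke_u\Psi_T$ for a bounded operator $K$ of party $l$.

The vector $\bar p\phi_T$ is a nonzero multiple of $\langle u|\phi_T\rangle\otimes\tilde u$. There is therefore an internal $s$, acting as a multiple of $|\tilde u'\rangle\langle\tilde u|$, with $\langle u'|(\bar\tau-\bar s\bar p)\phi_T=0$. By (7), $m=e_{u'}sK$ has the stated property. ∎

Fix a party $k$. A *vector over $w$* is a vector $\xi=m\Psi_w$, with $m$ a bounded operator of the parties other than $k$. Let $x$ be an internal polynomial of $k$ in a test through $w$, and let $\Pi$ be an external projector of $k$ or the identity. Then (7) gives
$$\bar\Pi\bar x\phi_w=0\quad\Longrightarrow\quad\Pi x\,\xi\approx0. \tag{8}$$

**Lemma 6.** *For tests $T,T'$ through $w$, $\mathbf j_{T,k}\Psi_w\approx\mathbf j_{T',k}\Psi_w$.*

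*Proof.* Assume $T\ne T'$ and abbreviate the two polynomials to $\mathbf j,\mathbf j'$. Lemma 5 with $u=u'$ gives $\mathbf j\Psi_w\approx m\Psi_w$ and $\mathbf j'\Psi_w\approx m'\Psi_w$. The operators $m,m'$ belong to different partners, so $\mathbf j\mathbf j'\Psi_w\approx mm'\Psi_w\approx\mathbf j'\mathbf j\Psi_w$. Also $\mathbf j^2\Psi_w\approx\mathbf j'^2\Psi_w\approx-\Psi_w$. Thus $\delta=(m-m')\Psi_w$ is a vector over $w$ with
$$(\mathbf j+\mathbf j')\delta\approx(\mathbf j+\mathbf j')(\mathbf j-\mathbf j')\Psi_w\approx0.$$

Let $\tau,\tau'$ be internal polynomials of the two tests that send $\phi_w$ to $\chi,\chi'$. For $v$ in a sign basis, write $\langle v|\chi\rangle/\langle v|\phi_w\rangle=\alpha+i\beta$, and let $P_v$ be the projector for $v$. By (5) and (8),
$$P_v\tau\delta\approx P_v(\alpha+\beta\mathbf j)\delta\approx P_v(\alpha-\beta\mathbf j')\delta\approx\pm P_v\tau'\delta.$$
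Summing over the basis gives $\tau\delta\approx\pm\tau'\delta$ for both signs, so $\tau\delta\approx0$. Applying an internal polynomial that sends $\chi$ back to $\phi_w$ gives $\delta\approx0$. ∎

**Lemma 7.** *For every point $w$, $\mathbf j_k\Psi_w\approx\mathbf j_{T,k}\Psi_w$ for all tests $T$ through $w$. Moreover $\rho\Psi_w\approx0$ for every core polynomial $\rho$ of party $k$ with $\bar\rho=0$.*

*Proof.* Take a walk $w=w_0,w_1,\dots$ that visits every point, changing one grid vector at each step. Write $\phi_t=\phi_{w_t}$. Consecutive points lie in a common test, which has an internal polynomial $\tau_t$ with $\bar\tau_t\phi_{t-1}=\phi_t$. Lemma 5 gives $\tau_t\Psi_{w_{t-1}}\approx m_t\Psi_{w_t}$. Hence $\xi_t=m_1\cdots m_t\Psi_{w_t}$ is a vector over $w_t$, with $\xi_0=\Psi_w$ and $\xi_t\approx\tau_t\xi_{t-1}$.

For $z\in\mathbb C$ put $z\cdot\xi_t=(\operatorname{Re}z+\operatorname{Im}z\,\mathbf j_{T,k})\xi_t$, where $T$ is a test through $w_t$. By Lemma 6 the choice of $T$ does not matter up to $\approx$. For a core vector $v$, (8) and (G2) give
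$$P_v\Big(\frac{z}{\langle v|\phi_t\rangle}\cdot\xi_t\Big)\approx P_v\Big(\frac{z}{\langle v|\phi_{t-1}\rangle}\cdot\xi_{t-1}\Big). \tag{9}$$

For each core basis $\mathcal V$ define the real-linear map
$$G_{\mathcal V}(\eta)=\sum_{v\in\mathcal V}P_v\Big(\frac{\langle v|\eta\rangle}{\langle v|\phi_0\rangle}\cdot\xi_0\Big),\qquad\eta\in H_k.$$
Iterating (9) gives $G_{\mathcal V}(z\phi_t)\approx z\cdot\xi_t$. The $\phi_t$ span $H_k$, so all the $G_{\mathcal V}$ agree, up to $\approx$, with one map $G$.

For $v\in\mathcal V$ we have $P_vG_{\mathcal V}(\eta)=G_{\mathcal V}(\bar P_v\eta)$. By induction, $xG(\eta)\approx G(\bar x\eta)$ for every core polynomial $x$ of party $k$. Take $\eta=\phi_w$, with $x=\mathbf j_k$ or $x=\rho$. ∎

### D. Proof of Theorem 1

Since $\sum_wE_w\ge1$, Lemma 7 shows that $\mathsf B$ controls every one-party core polynomial $\rho$ with $\bar\rho=0$.

For a test $T$ on $\{k,l\}$, summing over the grid vectors of $l$ gives $\mathbf j_k\Psi_T\approx\mathbf j_{T,k}\Psi_T$. The same holds with $k$ and $l$ exchanged, and (7) gives $\mathbf j_{T,k}\Psi_T\approx\mathbf j_{T,l}\Psi_T$. Summing over the tests on this pair shows that $\mathbf j_k-\mathbf j_l$ is controlled.

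Choose core polynomials $t^{(k)}_{ab}$ with value $|a\rangle\langle b|$. Modulo the left ideal generated by the relations just found, each one-party polynomial is a real combination of the $t^{(k)}_{ab}$ and $t^{(k)}_{ab}\mathbf j_k$. Each $\mathbf j_k$ can then be replaced by $\mathbf j_1$. So any core polynomial $x$ reduces to
$$\sum_{\vec a,\vec b}\prod_kt^{(k)}_{a_kb_k}\big(\operatorname{Re}\bar x_{\vec a\vec b}+\operatorname{Im}\bar x_{\vec a\vec b}\,\mathbf j_1\big),$$
and $x$ is controlled if $\bar x=0$.

Finally, if $\bar x\psi=0$ then $\bar x=\bar y\bar{\mathsf Z}$ for some core polynomial $y$. Both $x-y\mathsf Z$ and $\mathsf Z$ are controlled, the latter because $\mathsf Z^2\le C\mathsf Z\le C\mathsf B$. Hence $x$ is controlled. ∎

## V. Local inequalities for matrix product states

The functional (6) has exponentially many terms. For MPS it can be replaced by a sum of $N$ local terms.

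Let $\Gamma^1,\dots,\Gamma^d$ be $D\times D$ matrices. We take them linearly independent, which amounts to restricting each site to its support. They are *normal* if their products of some length $L$ span all $D\times D$ matrices. The same then holds for all greater lengths. Writing $\Gamma^{\vec a}$ for a product, define the state on a ring and the space on an interval $W$ by
$$\psi_N\propto\sum_{\vec a}\operatorname{tr}(\Gamma^{\vec a})|\vec a\rangle,\qquad \mathcal G_W=\Big\{\sum_{\vec a}\operatorname{tr}(X\Gamma^{\vec a})|\vec a\rangle:X\in\mathbb C^{D\times D}\Big\}.$$

The parent Hamiltonian is the sum of the translates of the projector onto $\mathcal G_W^\perp$, with $|W|=2L$. For normal matrices and all large $N$, its kernel is $\mathbb C\psi_N$ and its gap is at least a constant $\Delta>0$ [19].

**Theorem 8.** *Let $\Gamma$ be normal, with $\psi_N$ GME for all large $N$. There are a finite set of projective measurements on $\mathbb C^d$, a Bell functional $\mathsf h$ on finitely many consecutive sites, and constants $c,C>0$, all independent of $N$, with the following properties. For all large $N$, let $\mathsf B_N$ be the sum of the $N$ translates of $\mathsf h$. Then:*

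1. *$\langle\mathsf B_N\rangle\ge0$ for all quantum behaviours, with equality for $\psi_N$;*
2. *any realization with $\langle\mathsf B_N\rangle=\epsilon$ satisfies (2) for $\psi=\psi_N$ and $x=1$, with right side $C\sqrt\epsilon$;*
3. *$\langle\mathsf B_N\rangle\ge cN$ for all classical behaviours.*

The GME assumption excludes product states and independent interleaved chains.

### A. Cutting the chain

For a product bra $\langle\vec v|$, put $\Gamma(\vec v)=\sum_{\vec a}\langle\vec v|\vec a\rangle\Gamma^{\vec a}$.

**Lemma 9.** *(a) Some product vector $\vec v$ on finitely many sites has $\operatorname{rank}\Gamma(\vec v)=1$. (b) For some $\ell_1\ge1$, no tensor factorization of $\mathcal G_{[-\ell_1,\ell_1]}$ across a bipartition of the sites separates site 0 from site 1.*

The proof is in Appendix C. Let $\mathcal X$ be a frame, the same at every site, containing a basis through each factor of $\vec v$. A *cut* $E$ is the product of the projectors for the outcomes $\vec v$ on consecutive sites. A *local nullifier* on $W$ is a polynomial $x$ in $\mathcal X$, acting on $W$, with $\bar x\mathcal G_W=0$.

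**Lemma 10.** *Let $|W|\ge2$, and let $E',E''$ be cuts on either side of $W$, each separated from it by at least $L+\ell_1$ sites. There is a Bell functional on the cuts and the sites between them, independent of $N$ and tight for $\psi_N$, that controls $E'xE''$ for every local nullifier $x$ on $W$.*

*Proof.* Write $\Gamma(\vec v)=|\beta\rangle\langle\alpha|$. Conditioned on both cuts, the sites between them are in the pure state $\phi\propto\sum_{\vec a}\langle\alpha|\Gamma^{\vec a}|\beta\rangle|\vec a\rangle$, whatever $N$ is. By normality, its support on any interval $W'$ at least $L$ sites from both ends is $\mathcal G_{W'}$.

So the sites of $W$ have full support, and by Lemma 9(b) they lie in one GME factor of $\phi$. Every local nullifier on $W$ annihilates that factor. Take its parent inequality $\mathsf B$ from Theorem 1, with $\mathcal X$ prescribed on $W$, and extend the measurements arbitrarily outside the supports. The required functional is $E'\mathsf BE''$. ∎

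### B. Forcing the cuts to occur

Devices that never report a cut would pass all the tests of Lemma 10. We now build a term that penalizes this and still vanishes on $\psi_N$.

For a Hermitian operator $O$ on an interval, put $\mathbb E_O(X)=\sum\langle\vec b|O|\vec a\rangle\,\Gamma^{\vec a}X\Gamma^{\vec b\dagger}$. This is a real-linear map on Hermitian matrices, and $\mathbb E_{O\otimes O'}=\mathbb E_O\mathbb E_{O'}$. If $\mathbb E_O=0$, then all matrix elements of $O$ between vectors of $\mathcal G_W$ vanish. By normality, every real-linear map on Hermitian matrices is $\mathbb E_O$ for some $O$ on $L$ sites.

A *cell* is a cut $E$ with $L$ further sites on each side. Since $\mathbb E_{\bar E}\ne0$ and a full matrix algebra is simple, there are Hermitian $O_\alpha,O'_\alpha$ on the two sides with $\sum_\alpha\mathbb E_{O_\alpha}\mathbb E_{\bar E}\mathbb E_{O'_\alpha}=\mathbb E_{\mathbb I}$, where $\mathbb I$ acts on the cell.

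Let $\mathsf D$ be a Bell functional in $\mathcal X$ with value $\sum_\alpha O_\alpha\otimes O'_\alpha$, and let $\mathcal P$ project onto $\mathcal G_{\rm cell}$. Put $\mathsf a=1-\mathsf DE$, and choose a Bell functional $\mathsf b$ in $\mathcal X$ with $\bar{\mathsf b}=i[\bar{\mathsf a},\mathcal P]$. With $C_0$ a bound on $\|\mathsf D\|$,
$$(\bar{\mathsf a}+i\bar{\mathsf b})\mathcal P=\mathcal P\bar{\mathsf a}\mathcal P=0,\qquad 1\le C_0E+\mathsf a. \tag{10}$$

A *block* consists of $n$ consecutive disjoint cells and one extra site. On that site put $J=i\,\operatorname{sgn}(-i\mathbf j)$, with $\operatorname{sgn}0=1$. Then $J^\dagger=-J$, $J^2=-1$ and $|J-\mathbf j|\le|1+\mathbf j^2|$. Labelling the cells by $s$, define
$$\nu_s=\mathsf a_s+J\mathsf b_s,\qquad\nu=\frac1n\sum_s\nu_s,\qquad S=\nu^\dagger\nu,\qquad Y=\frac1{n^2}\sum_s\nu_s^\dagger\nu_s.$$
Operators of different cells commute, so the terms linear in $J$ cancel in
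$$\mathsf t:=S-Y=\frac1{n^2}\sum_{s\ne s'}(\mathsf a_s\mathsf a_{s'}+\mathsf b_s\mathsf b_{s'}). \tag{11}$$
Thus $\mathsf t$ is a Bell functional. It vanishes on the reference by (10).

We need two facts about $Y$. First, $\|Y\|\le C_1/n$ with $C_1$ independent of $n$. Second, $\nu_s=(\mathsf a_s+\mathbf j\mathsf b_s)+\mathsf b_s(J-\mathbf j)$, so $Y$ is at most a finite sum of terms $x^\dagger x$ with $x$ a local nullifier on the block.

Averaging (10) over the cells and using $\nu+\nu^\dagger\le1+S$ gives
$$1\le\mathsf u+S,\qquad \mathsf u:=\frac{2C_0}n\sum_sE_s\le2C_0. \tag{12}$$

### C. Proof of Theorem 8

Put $\kappa=1+2C_0$ and fix $n\ge2\kappa C_1$. Place three blocks in a row, separated by $L+\ell_1$ sites. Mark operators of the left and right blocks with one and two primes. Using (12) twice,
$$1\le\mathsf u'\mathsf u''+S'+2C_0S''. \tag{13}$$
Let $\mathsf G$ be the sum of the functionals of Lemma 10, with $W$ the middle block, over all pairs of cuts from the two outer blocks.

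Let $K\ge0$ act on the middle block, have norm at most $k_0$, and be at most a fixed finite sum of terms $x^\dagger x$ with $x$ a local nullifier. Lemma 10 gives $K\mathsf u'\mathsf u''\le\mu_K\mathsf G$ for a constant $\mu_K$. Multiply (13) by $K$, which commutes with every term. Writing $[\,\cdot\,]$ for the sum over all translates, we obtain
$$[K]\le\mu_K[\mathsf G]+\kappa k_0[S]. \tag{14}$$

For $K=Y$ the last term is at most $\frac12[S]$. Define $\mathsf h=\mathsf t+(\mu_Y+1)\mathsf G$, and give every site all the settings that occur in it. By (11) and (14),
$$\mathsf B_N\ge\tfrac12[S]+[\mathsf G]\ge0.$$
Both $\mathsf t$ and $\mathsf G$ vanish on $\psi_N$, which proves claim 1. Using (14) again, every local nullifier $x$ that fits in a block satisfies
$$[x^\dagger x]\le C_x\mathsf B_N, \tag{15}$$
with $C_x$ independent of $N$.

For claim 2, let $q$ represent a term of the parent Hamiltonian and put $y=\mathbf j_1-\mathbf j_2$. Apply (15) to $q$, to $y$ and to the polynomials $\rho_\alpha$ that Lemma 3 assigns to them. This gives
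$$\langle U\Psi|\,[\hat q^\dagger\hat q+\hat y^\dagger\hat y]\,|U\Psi\rangle\le C\epsilon.$$
The operator is diagonal in the flags, and it is at least 4 when they are not all equal. When they are equal, it is the parent Hamiltonian or its conjugate. Its gap is therefore at least $\min(\Delta,4)$, and claim 2 follows. For POVMs, compose $U$ with the Naimark isometries.

For claim 3, a deterministic strategy assigns a real number to every polynomial. The local nullifier $x=1+\mathbf j^2$ then has $x^\dagger x\ge1$, and (15) gives $\mathsf B_N\ge N/C_x$. ∎

**Remark.** If the settings are chosen uniformly at random, each translate of $\mathsf h$ has a bounded unbiased estimator. For independent, identical rounds, Hoeffding's inequality shows that $O(N^2\delta^{-2}\log(1/p))$ rounds estimate $\epsilon$ to within $\delta$, with failure probability $p$. This suffices to certify infidelity $O(\delta)$.

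## VI. Examples

*Tensor network states.* Theorem 1 applies to every GME tensor network state, including the qubit trees of Ref. [5], trees of higher bond dimension and networks with loops.

*The AKLT chain.* The spin-1 chain of Ref. [20] has the three Pauli matrices as its $\Gamma^a$, so it is normal with $L=2$. For large $N$, two neighbouring sites have a four-dimensional support and each has full local support. They cannot be in a product state, so $\psi_N$ is GME and Theorem 8 applies.

*AKLT states on graphs.* On a connected $z$-regular graph, place a singlet on each edge and project the $z$ qubits at each vertex onto their symmetric subspace. The result is the unique zero-energy state of the sum, over edges, of the projectors onto total spin $z$ [21]. Let $\Delta$ be the gap of this Hamiltonian.

**Proposition 11.** *Suppose that $z\ge2$ and the graph has no cycle shorter than five. The AKLT state saturates a quantum Bell inequality of finite range and is self-tested by it with error $C\sqrt{\epsilon/\min(\Delta,4)}$. The range, the number of settings and $C$ depend only on $z$. One reference measurement is a POVM.*

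*Proof.* Spin coherent states resolve the identity, so by Carathéodory's theorem finitely many of them form a POVM. For an edge $\{k,l\}$, let $R$ consist of $k$, $l$ and their neighbours. It induces a tree. Measure the POVM on all vertices outside $R$ that are adjacent to it. Every outcome fixes the qubits on the edges leaving $R$, so $R$ is left in a pure state.

Symmetrizing one qubit with fixed qubits is an injective map, and this is what each leaf of $R$ does. The support on $\{k,l\}$ is therefore independent of the outcome. It is rotation invariant and contains no spin $z$. Hence $k$ and $l$ have full support and lie in one GME factor.

Multiply the parent inequality of that factor by the projectors of the outcome, and sum over outcomes. These projectors sum to the identity, so the result controls $\mathbf j_k-\mathbf j_l$, the spin-$z$ projector and all one-site polynomials with $\bar\rho=0$ at $k$ and $l$. Sum over edges and conclude as in claim 2 of Theorem 8. ∎

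For the honeycomb lattice, numerically assisted arguments give a uniform gap [22]. Granting them, the robustness is independent of the lattice size.

## VII. Conclusion

Every GME pure state is robustly self-tested by one tight quantum Bell inequality. For normal MPS the inequality is local, and its value bounds the infidelity with a size-independent constant, as the energy of a gapped parent Hamiltonian does for trusted devices.

This generality has a cost. The inequalities of Ref. [5] use two binary settings per party, and some have an exponential quantum-to-classical ratio. We retain neither feature. Theorem 1 may use exponentially many settings, and we have not estimated how the constants in Theorem 8 depend on $\Gamma$. Reducing these costs, and extending Theorem 8 to all injective states in two dimensions, remain open.

## Appendix A: Proof of Lemma 4

Write $\phi=\sum_{a=1}^r\lambda_a|aa\rangle$, with $r\ge2$ and $\lambda_a>0$. We specify the internal measurements on the supports and add the orthogonal complement to an arbitrary outcome.

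For $a<b$ put
$$c=\frac{\lambda_a^2-\lambda_b^2}{\lambda_a^2+\lambda_b^2},\qquad s=\frac{2\lambda_a\lambda_b}{\lambda_a^2+\lambda_b^2},\qquad\beta=\arcsin\frac s{\sqrt2}.$$
For $z\in\{1,i\}$ put
$$\bar Z=|a\rangle\langle a|-|b\rangle\langle b|,\qquad\bar X^z_{ab}=z|a\rangle\langle b|+z^*|b\rangle\langle a|,\qquad\bar B_\pm=\cos\beta\,\bar Z\pm\sin\beta\,(\bar X^z_{ab})^T.$$

Each party receives the following measurements:

- the Schmidt basis, with projectors $P_a$ for Alice and $P'_a$ for Bob;
- all the observables $X^z_{ab}$ and $B_\pm$, with outcomes $0,\pm1$;
- eigenbases of $O_\mu$ and of $O_\mu+O_{\mu'}$, for a basis $\{O_\mu\}$ of the Hermitian matrices;
- the binary measurements specified in Step 4.

We close both lists under conjugation by the finite group of diagonal matrices $\omega$ with entries in $\{\pm1,\pm i\}$. Claim 1 holds because the lists contain frames.

The functional $\mathsf F$ is the sum of the finitely many tight functionals introduced below, together with their versions with the parties exchanged. We write $x\equiv y$ if $x-y$ is controlled by those introduced so far.

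**Step 1: two Schmidt levels.** Fix $a,b,z$. Let $X=X^z_{ab}$ and $Z=P_a-P_b$ belong to Alice. For Bob put
$$\tilde Z=\frac{B_++B_-}{2\cos\beta},\qquad\tilde X=\frac{B_+-B_-}{2\sin\beta}.$$
Since $(1+c)\lambda_b=s\lambda_a$ and $(1-c)\lambda_a=s\lambda_b$, the Hermitian polynomials
$$N_0=Z-\tilde Z,\qquad N_1=X(1-c\tilde Z)-s\tilde X,\qquad N_2=c(1-X^2)\tilde Z$$
are nullifiers. The first two are the two-qubit nullifiers of Ref. [23], applied to a pair of Schmidt levels as in Ref. [7]. The third accounts for the outcome 0.

The definitions give
$$(1+c^2)\tilde Z^2+s^2\tilde X^2=B_+^2+B_-^2,\qquad\{\tilde Z,\tilde X\}=\frac{B_+^2-B_-^2}{\sin2\beta}.$$
Therefore
$$\sum_{\mu=0}^2N_\mu^2=Z^2+X^2+B_+^2+B_-^2-2(Z+cX^2)\tilde Z-2sX\tilde X+\frac{sc}{\sin2\beta}X(B_+^2-B_-^2).$$
The square of an observable is linear in its projectors, so this is a tight Bell functional. So are $(P_f-P'_f)^2$, $(B_\pm^2-Z^2)^2$ and $(X^2-P'_a-P'_b)^2$. We include them all.

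Now $\tilde Z\equiv Z$, $s\tilde X\equiv X(1-cZ)$ and $\{\tilde Z,\tilde X\}\equiv0$. Since the parties commute,
$$0\equiv s\{\tilde Z,\tilde X\}\equiv\{Z,X\}(1-cZ).$$
Write $Z=\sum_e\zeta_eP_e$. Multiplying on the left by $P_eP'_f$ and using $P'_f\equiv P_f$ gives $(\zeta_e+\zeta_f)(1-c\zeta_f)P_eXP'_f\equiv0$. For $f\notin\{a,b\}$ we also have $XP'_f=XP'_fX^2\equiv0$. As $|c|<1$,
$$P_eX^z_{ab}P'_f\equiv0\quad\text{unless }\{e,f\}=\{a,b\}. \tag{A1}$$

**Step 2: arbitrary projectors.** Put $\Lambda=\sum_a\lambda_aP_a$. For a Hermitian matrix $O$ define Alice's polynomial
$$\Sigma(O)=\sum_aO_{aa}P_a+\sum_{a<b}\big(\operatorname{Re}O_{ab}\,X^1_{ab}+\operatorname{Im}O_{ab}\,X^i_{ab}\big),$$
whose reference value is $O$.

Let $R$ be an internal projector of Bob, and let $R_\omega$ be one with value $\omega\bar R\omega^\dagger$, where $R_{\mathbb I}=R$. Put $O=\bar\Lambda^{-1}\bar R^T\bar\Lambda^{-1}$ and $D_\omega=\Sigma(\omega^\dagger O\omega)$. Then $N_\omega=\Lambda^{-1}R_\omega-\Lambda D_\omega$ is a nullifier, and
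$$N_\omega^\dagger N_\omega=\Lambda^{-2}R_\omega-2D_\omega R_\omega+D_\omega\Lambda^2D_\omega.$$

For uniformly random $\omega$, the coefficients of the $X^z_{ab}$ in $D_\omega$ are uncorrelated, with mean zero and variance $|O_{ab}|^2/2$. The average of $N_\omega^\dagger N_\omega$ is thus a Bell functional plus a nonnegative combination of the operators
$$X\Lambda^2X=\sum_{e,f}\lambda_e^2\,(P_eXP'_f)^\dagger(P_eXP'_f),\qquad X=X^z_{ab}.$$

The two terms with $\{e,f\}=\{a,b\}$ are at most $\lambda_e^2P'_f$, with equal expectation values in the reference. By (A1), the other terms are at most a multiple of the sum of the functionals of Step 1. These replacements bound the average from above by a Bell functional whose reference value is zero. It is tight and controls $N_{\mathbb I}$, so
$$R\equiv\Lambda^2\,\Sigma(\bar\Lambda^{-1}\bar R^T\bar\Lambda^{-1}). \tag{A2}$$

**Step 3: all internal nullifiers.** By (A2), each internal projector of Bob is congruent to a polynomial of Alice. Hence Bob's controlled internal polynomials form a two-sided ideal in his internal algebra. Call the quotient $\mathcal Q$.

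The right side of (A2) is linear in $\bar R$. So $\bar R\mapsto R$ extends to a well-defined linear map $\vartheta$ from the Hermitian matrices to $\mathcal Q$. We have $\vartheta(O)^2=\vartheta(O^2)$ whenever $O$ is diagonal in an internal basis. Polarization with the $O_\mu+O_{\mu'}$ shows that $\vartheta$ preserves anticommutators.

We use the theorem of Jacobson and Rickart [24]: a Jordan homomorphism from the $r\times r$ complex matrices, $r\ge2$, into an associative algebra is the sum of a homomorphism $\vartheta_+$ and an antihomomorphism $\vartheta_-$ whose ranges annihilate each other. Apply it to the complexification of $\vartheta$.

Then $O\mapsto\vartheta_+(O)+\vartheta_-(O^\dagger)$ is a homomorphism of real algebras extending $\vartheta$. It sends $\bar y$ to the class of $y$, for every internal polynomial $y$ of Bob. So $y\equiv0$ whenever $\bar y$ vanishes on $Q_B$.

By (A2) with the parties exchanged, any internal polynomial $x$ is congruent to such a $y$. If $x$ is a nullifier then $\bar y\phi=0$, so $\bar y$ vanishes on $Q_B$ and $x\equiv0$.

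**Step 4: external projectors.** For an external projector $\Pi$ of Alice, let $K=Q_A\cap\ker\bar\Pi$. Give Bob the binary measurement $\{R,1-R\}$, where $\bar R$ projects onto $\{u\in Q_B:\langle u|\phi\rangle\in K\}$. The projector $\Pi R$ is a tight functional, so $\Pi R\equiv0$. The vectors $\bar y\bar R\phi$, with $y$ internal to Bob, fill $K\otimes Q_B$. Define $K'$ and $R'$ in the same way for $\Pi'$.

If $\Pi\Pi'x$ is a nullifier, then $\bar x\phi\in K\otimes Q_B+Q_A\otimes K'$. By Step 3, $x\equiv yR+y'R'$ with $y$ internal to Bob and $y'$ internal to Alice. Hence $\Pi\Pi'x\equiv\Pi'y\,\Pi R+\Pi y'\,\Pi'R'\equiv0$. ∎

## Appendix B: The extraction isometry

*Proof of Lemma 3.* We use a version of the standard swap construction [3, 17]. Consider one party, and call $\rho$ a *relation* if $\bar\rho=0$. Choose polynomials $t_a$ with $\bar t_a=|1\rangle\langle a|$ and set
$$V=\sum_{a}\sum_{\sigma=\pm}|a\rangle|\sigma\rangle\otimes\tfrac12(1-\sigma i\,\mathbf j)\,t_a.$$
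The polynomials $t_ax-\sum_b(\operatorname{Re}\bar x_{ab}+\operatorname{Im}\bar x_{ab}\,\mathbf j)t_b$ are relations, and $(1-\sigma i\mathbf j)(\mathbf j-\sigma i)=-\sigma i(1+\mathbf j^2)$. So each component of $Vx-\hat xV$ is a complex combination of relations. Also $V^\dagger V-1=\frac12\sum_at_a^\dagger(1-\mathbf j^2)t_a-1$ is a relation.

After enlarging the junk space, the polar decomposition gives $V=U|V|$ with $U$ an isometry. Then
$$V-U=U(|V|+1)^{-1}(V^\dagger V-1).$$
Thus $Ux-\hat xU$ is a finite sum of bounded operators times relations. For a monomial in several parties, exchange the factors one party at a time. Linearity gives (3). ∎

*POVMs in Corollary 2.* Let $W=\bigotimes_kW_k$ be Naimark isometries, with effects $A=W_k^\dagger PW_k$. It suffices to show $x[P]W\Psi\approx Wx[A]\Psi$ for monomials $x$, which we do by induction.

Suppose it holds for $x$, and let $P$ belong to party $k$. Since $\psi$ has full support at $k$, some polynomial $y$ of the other parties has $\bar y\psi=\bar P\bar x\psi$. So $Px[P]W\Psi\approx y[P]W\Psi$, and the latter vector is fixed by $W_kW_k^\dagger$. Therefore
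$$Px[P]W\Psi\approx W_kW_k^\dagger P\,Wx[A]\Psi=WAx[A]\Psi.\qquad∎$$

## Appendix C: Proof of Lemma 9

(a) Among the nonzero matrices $\Gamma(\vec v)$ of all lengths, choose one of least rank $r$. Write it as $M=M_1M_2$, where $M_1$ has $r$ columns and $M_2$ has $r$ rows.

For product bras on $L$ sites, the $r\times r$ matrices $F(\vec v)=M_2\Gamma(\vec v)M_1$ span all $r\times r$ matrices, by normality. Each is zero or invertible, because $M\Gamma(\vec v)M$ has the same rank as $F(\vec v)$.

If $\vec v$ and $\vec v'$ differ at one site, all linear combinations of $F(\vec v)$ and $F(\vec v')$ are values of $F$. Some nontrivial combination is singular, hence zero. Choose a generic product basis, on which $F$ never vanishes. Changing one site at a time shows that all values of $F$ on this basis are proportional. They span a space of dimension $r^2$, so $r=1$.

(b) Call two sites of $\mathbb Z$ *linked* if, for some interval $W$ containing both, no factorization of $\mathcal G_W$ separates them. For $W\subset W'$, the support of $\mathcal G_{W'}$ on $W$ is $\mathcal G_W$. A factorization on $W'$ therefore induces one on $W$, and links persist in larger intervals. Being linked is thus a translation-invariant equivalence relation, so it is congruence modulo some $p\ge0$. We must show that $p=1$.

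Suppose not, and put $p'=\max(p,2)$. The subsets across which a subspace factorizes are closed under complements and intersections, as one sees by taking partial traces of its projector. Each minimal such subset for $\mathcal G_W$ consists of linked sites. Hence every $\mathcal G_W$ factorizes between the multiples of $p'$ and the remaining sites.

If $p'$ divides $N$, the kernels of all terms of the parent Hamiltonian factorize across one common bipartition. So does their intersection, which for large $N$ is $\mathbb C\psi_N$. This contradicts the assumption that $\psi_N$ is GME. ∎
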